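\documentclass[leqno,10pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\MC}{\mathcal{MC}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ric}{Ric}

\begin{document}
\title[Shortest idempotents of the algebra of Weyl tensors]{The Killing form and the shortest idempotents of the algebra of Weyl curvature tensors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Hamilton's quadratic map makes the Weyl curvature tensors on an $n$-dimensional Euclidean vector space into a commutative algebra. Fox proved that its Killing form is a multiple of the inner product. The multiple is shown here to be $(n-1)(2n-1)/16$.

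The norm of the multiplication, and the idempotents that realize it, are determined when $n\geq 78$ and when $n=5$. They are the Weyl tensors of a balanced product of two spheres in the first case and of the complex projective plane in the second, as predicted by a conjecture of B\"ohm and Wilking. In the remaining dimensions the norm is determined up to a factor smaller than $1.14$.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
Let $(V,h)$ be a Euclidean vector space of dimension $n\geq 4$. Write $\MC$ for the space of algebraic curvature tensors on $V$ and $\W\subset\MC$ for the subspace of Ricci-flat, or \emph{Weyl}, tensors. The reaction term in the evolution of curvature under the Ricci flow \cite{Hamilton} is the quadratic map
\begin{equation}\label{product}
(R\ast R)_{ijkl}=H_{ijkl}-H_{ijlk}+H_{ikjl}-H_{iljk},\qquad H_{ijkl}=\sum_{p,q}R_{ipjq}R_{kplq}.
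\end{equation}
Its polarization is a commutative multiplication $\ast$ on $\MC$, and $\W$ is a subalgebra. If $\la\cdot,\cdot\ra$ denotes complete contraction, then $\la R\ast R',R''\ra$ is symmetric in its three arguments \cite{Huisken,Fox}.

Let $L(R)$ be multiplication by $R$ on $\W$. The main theorem of Fox \cite[Theorem 1.3]{Fox} states that $\tr L(R)=0$, that the Killing form $\tr L(R)L(R')$ equals $\kappa\la R,R'\ra$ for some $\kappa>0$, and that $\W$ is simple when $n>4$. The value of $\kappa$ is left open there except when $n=4$. The Killing form measures the Hilbert--Schmidt norm of $L(R)$. This paper computes that norm, and then addresses the harder problem of the best bound on the operator norm of $L(R)$.

The latter is a problem about idempotents. Put
\[
\ell_n=\min\{|R|^2: R\in\W,\ R\ast R=R\neq0\}.
\]
By Lagrange's rule, the maximum of $\la R\ast R,R\ra$ on the unit sphere of $\W$ is $\ell_n^{-1/2}$, and the maximizers are the normalized shortest idempotents. A symmetric trilinear form on a Euclidean space has the same norm as its cubic form \cite{Banach}. Hence
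\begin{equation}\label{norm}
|R\ast R'|\leq \ell_n^{-1/2}|R|\,|R'|,\qquad R,R'\in\W,
\end{equation}
and the constant is optimal.

Two idempotents from \cite[Sections 7 and 10]{Fox} compete for the minimum. The first, $\E$, is a multiple of the Weyl tensor of $\mathbb{CP}^2$, extended by zero from $\R^4$ to $V$. It has $|\E|^2=8/3$. The second, $\B_n$, is the Weyl tensor of $S^{n_1}\times S^{n_2}$ with its Einstein product metric normalized by $\Ric=h$, where $n_1=\lfloor n/2\rfloor$ and $n_2=\lceil n/2\rceil$. Its squared norm is
\[
\sigma_n=\frac{2(n-2)n_1n_2}{(n-1)(n_1-1)(n_2-1)}=
\begin{cases}\dfrac{2n^2}{(n-1)(n-2)}&n\text{ even},\\[2ex] \dfrac{2(n+1)(n-2)}{(n-1)(n-3)}&n\text{ odd}.\end{cases}
\]
One has $\sigma_n<8/3$ exactly when $n\geq12$, and $\sigma_n\leq 52/25$ exactly when $n\geq78$.

\begin{theorem}\label{main}
Let $(V,h)$ be a Euclidean vector space of dimension $n\geq4$.
\begin{enumerate}
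\item For all $R,R'\in\W$,
\[
\tr L(R)L(R')=\tfrac{1}{16}(n-1)(2n-1)\la R,R'\ra .
\]
\item If $n\geq78$, then $\ell_n=\sigma_n$, and the shortest nonzero idempotents of $\W$ form the orbit $O(n)\cdot\B_n$.
\item If $n=5$, then $\ell_n=8/3$, and the shortest nonzero idempotents of $\W$ form the orbit $O(5)\cdot\E$.
\item If $6\leq n\leq77$, then $52/25<\ell_n\leq\min\{8/3,\sigma_n\}$.
\end{enumerate}
\end{theorem}

\begin{proof}
Claim (1) is Corollary \ref{killing} and claim (3) is Theorem \ref{five}. By Theorem \ref{gap}, a nonzero idempotent with $|R|^2\leq52/25$ has $|R|^2\geq\sigma_n$, with equality only on the orbit of $\B_n$. This gives (2) and the lower bound in (4). The idempotents $\E$ and $\B_n$ give the upper bound.
\end{proof}

\begin{remark}
Claim (1) is a polynomial identity. By complexification it holds for metrics of every signature.
\end{remark}

A conjecture of B\"ohm and Wilking, recorded by Poljsak \cite[Conjecture A]{Poljsak}, predicts that $\ell_n=\min\{8/3,\sigma_n\}$ for all $n$. Theorem \ref{main} proves this prediction for $n=5$ and $n\geq78$. \emph{It is not proved here for $6\leq n\leq 77$.} In that range, claim (4) gives the constant in \eqref{norm} to within a factor $(50/39)^{1/2}<1.14$.

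The case $n=4$ is classical. J\"ager \cite{Jager} characterized the Weyl tensor of $S^m\times S^m$ as a maximizer under additional hypotheses. Idempotents that are diagonal in a basis $e_i\wedge e_j$ are studied in \cite{DGK}. The author recalls that B\"ohm and Wilking announced a result of the type of (2) for sufficiently large even $n$, in lectures on the Ricci flow in high dimensions, but knows of no published proof or explicit threshold.

The dimension-free estimate used in pinching theorems goes back to Huisken \cite{Huisken}. In the present normalization it is $\la R\ast R,R\ra\leq\tfrac52|R|^3$; see \cite[Section 4.1]{Tran}. For $n\leq 77$, Theorem \ref{main} replaces $5/2$ by $5/\sqrt{52}<0.694$, and for larger $n$ by the optimal constant, which is less than $1/\sqrt2$. On numerical evidence, Branca, Catino, Dameno and Mastrolia \cite{BCDM} conjectured that the optimal constant is $\sqrt6/4$. Claim (3) confirms this for $n=5$, while $\B_n$ shows that it fails for $n\geq12$.

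The following consequences are proved in Section \ref{consequences}.

\begin{corollary}\label{full}
In every dimension, $|R\ast R'|\leq 2^{-1/2}|R|\,|R'|$ for all $R,R'\in\MC$, and no smaller constant works in all dimensions. For $n\geq26$ the optimal constant is $\bigl((n-1)/2n\bigr)^{1/2}$.
\end{corollary}

\begin{corollary}\label{einstein}
Let $(M,h)$ be a closed connected Riemannian manifold of dimension $n\geq78$ with $\Ric=h$. If its Weyl tensor satisfies $|W|^2\leq\sigma_n$ everywhere, then $M$ is locally isometric to a round sphere or to the Einstein product $S^{n_1}\times S^{n_2}$.
\end{corollary}

The proof of Theorem \ref{gap} uses the operators that an idempotent induces on two-forms and on symmetric two-tensors. The idempotent equation fixes a weighted sum of the traces of their cubes. Section \ref{twoforms} shows that for a short idempotent the first trace is small, so the second is large. Section \ref{symmetric} shows that the second can be large only if the operator on symmetric tensors has a large eigenvalue. Section \ref{large} shows that such an eigenvalue leads to the product of spheres.

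\section{Notation and conventions}
Components are taken in orthonormal bases, and $R_{ijij}$ is a sectional curvature. This sign is opposite to that of \cite{Fox}, and $R\mapsto-R$ carries the product used there to \eqref{product}. Extension by zero to a larger Euclidean space is an isometric homomorphism that preserves Weyl tensors.

The space $\Lambda^2V$ is identified with $\mathfrak{so}(V)$, and the $e_i\wedge e_j$ with $i<j$ are orthonormal. The space $S^2V$ carries the inner product $\tr(gg')$. A tensor $R\in\MC$ determines self-adjoint operators $A$ on $\Lambda^2V$ and $B$ on $S^2V$ by
\[
\la A(e_i\wedge e_j),e_k\wedge e_l\ra=R_{ijkl},\qquad (Bg)_{ij}=\sum_{p,q}R_{ipjq}g_{pq}.
\]
Their largest eigenvalues are denoted $\nu$ and $\mu$, respectively, and $\rho=\tfrac14|R|^2$. The following identities are in \cite[Sections 4 and 5]{Fox}:
\begin{equation}\label{traces}
\begin{gathered}
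\tr A^2=\rho,\qquad \tr B^2=3\rho,\qquad \la R\ast R,R\ra=6\tr A^3+2\tr B^3,\\
Bh=\Ric(R),\qquad \Ric(R\ast R)=B(\Ric(R)).
\end{gathered}
\end{equation}
In particular, an idempotent satisfies
\begin{equation}\label{cubes}
3\tr A^3+\tr B^3=2\rho .
\end{equation}
If $R\in\W$ is nonzero, then $A$ and $B$ are trace-free, so $\nu>0$ and $\mu>0$.

The operator on $\Lambda^2V$ determined by $R\ast R$ is $A^2+A^\#$, where \cite{BW}
\begin{equation}\label{sharp}
\la A^\#\omega,\omega\ra=-\tfrac12\tr(\ad_\omega A\ad_\omega A).
\end{equation}
By \cite[Section 5]{Fox}, multiplication by $R$ is $\tfrac14$ of the sum, over ordered pairs of distinct tensor slots, of the operator $\alpha_{ij}\mapsto\sum R_{ipjq}\alpha_{pq}$. Let $\omega_a$ be an orthonormal eigenbasis of $A$ with eigenvalues $\nu_a$, and let $\pi$ be the action of $\mathfrak{so}(V)$ on tensors. Then $R_{ipjq}=\sum_a\nu_a(\omega_a)_{ip}(\omega_a)_{jq}$ and $\sum_a\nu_a\omega_a^2=-\Ric(R)$. Hence
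\begin{equation}\label{casimir}
L(R)=\tfrac14\sum_a\nu_a\pi(\omega_a)^2,\qquad R\in\W.
\end{equation}
Finally, $x_+=\max\{x,0\}$.

\section{The spectrum of $L(\E)$ and the Killing form}
This section diagonalizes $L(\E)$. The result yields the Killing form and shows that $\E$ is far from every other short idempotent. The local behavior of the cubic form near $\E$ was analyzed by Poljsak \cite{Poljsak}.

Let $\omega_1,\omega_2,\omega_3$ be an orthonormal basis of the self-dual two-forms on an oriented $\R^4\subset V$. The tensor $\E$ is defined by the operator
\[
A=\tfrac23\omega_1\otimes\omega_1-\tfrac13\omega_2\otimes\omega_2-\tfrac13\omega_3\otimes\omega_3 .
\]

\begin{lemma}\label{spectrum}
Let $N=n-4$. Apart from $0$, the eigenvalues of $L(\E)$ on $\W$ and their multiplicities are
\[
\begin{array}{c|cccccc}
\text{eigenvalue}&1&\frac12&\frac13&-\frac16&-\frac12&-1\\[2pt]\hline
\text{multiplicity}&1&4N+2&N(2N+1)&2N(2N+1)&4N&2
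\end{array}
\]
The $\tfrac12$-eigenspace is the tangent space to $O(n)\cdot\E$ at $\E$.
\end{lemma}

\begin{proof}
The $\omega_a$ span a copy of $\mathfrak{su}(2)$, and $\pi(\omega_a)=i\sqrt2J_a$ for standard angular momentum operators $J_a$. By \eqref{casimir}, $L(\E)$ acts on a vector of spin $j$ and $J_1$-weight $m$ by the scalar
\[
\tfrac16\bigl(j(j+1)-3m^2\bigr).
\]
This vanishes for $j\leq\tfrac12$. Write $[j]$ for the complex representation of spin $j$. After complexification,
\[
V=2[\tfrac12]+N[0],\qquad \Lambda^2V=[1]+2N[\tfrac12]+\Bigl(3+\tbinom N2\Bigr)[0].
\]
Modulo summands of spin at most $\tfrac12$, it follows that $S^2V=3[1]$, that $\Lambda^4V=\binom N2[1]$, and that
\[
S^2\Lambda^2V=[2]+2N[\tfrac32]+\Bigl(3+\tbinom N2+N(2N+1)\Bigr)[1].
\]
Since $S^2\Lambda^2V\simeq\W\oplus S^2V\oplus\Lambda^4V$, the relevant part of $\W$ is $[2]+2N[\tfrac32]+N(2N+1)[1]$. This gives the table. The tensor $\E$ has spin $2$ and weight $0$, so it spans the $1$-eigenspace.

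Differentiating $\E\ast\E=\E$ along the orbit shows that tangent vectors have eigenvalue $\tfrac12$. The stabilizer of $\E$ preserves the line through $\omega_1$, so its Lie algebra lies in $\mathfrak u(2)\oplus\mathfrak{so}(N)$. The orbit therefore has dimension at least $\binom n2-4-\binom N2=4N+2$.
\end{proof}

\begin{corollary}\label{killing}
The Killing form of $\W$ is $\tfrac1{16}(n-1)(2n-1)\la\cdot,\cdot\ra$.
\end{corollary}

\begin{proof}
By Lemma \ref{spectrum},
\[
\tr L(\E)^2=\tfrac72+2N+\tfrac16N(2N+1)=\tfrac16(n-1)(2n-1).
\]
The Killing form is a multiple of the inner product \cite[Theorem 1.3]{Fox}, and $|\E|^2=8/3$.
\end{proof}

\begin{lemma}\label{basin}
Let $R\in\W$ be an idempotent with $|R|^2\leq8/3$ that does not lie in $O(n)\cdot\E$. For every oriented $\R^4\subset V$ and every orthonormal basis $\omega_1,\omega_2,\omega_3$ of its self-dual two-forms,
\[
\la A\omega_1,\omega_1\ra-\tfrac12\la A\omega_2,\omega_2\ra-\tfrac12\la A\omega_3,\omega_3\ra\leq\tfrac12 .
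\]
\end{lemma}

\begin{proof}
The left side is $t=\la R,\E\ra/|\E|^2$ for the corresponding point $\E$ of the orbit. Choose the point that maximizes $t$. Then $t<1$ by the Cauchy--Schwarz inequality. Moreover $R=t\E+R'$ with $R'$ orthogonal to $\E$ and to the tangent space of the orbit. Lemma \ref{spectrum} gives
\[
t|\E|^2=\la R\ast R,\E\ra=\la L(\E)R,R\ra\leq t^2|\E|^2+\tfrac13|R'|^2 .
\]
Hence $|R|^2\geq(3t-2t^2)|\E|^2$, which exceeds $|\E|^2$ if $\tfrac12<t<1$.
\end{proof}

\section{Action of an idempotent on two-forms}\label{twoforms}
This section bounds $\tr A^3$ by testing the idempotent equation on a top eigenvector of $A$. Let $A_-$ be the negative part of $A$.

\begin{lemma}\label{Alemma}
Every nonzero idempotent $R\in\W$ satisfies $2\nu-\nu^2-\rho\leq\tr A_-^2$.
\end{lemma}

\begin{proof}
Extending by zero, assume that $n$ is even. Write a unit $\nu$-eigenvector as $\omega=\sum_ka_k\theta_k$, where $\theta_k=e_{2k-1}\wedge e_{2k}$, $a_k\geq0$ and $\sum a_k^2=1$. Put
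\[
z_{\pm k}=(e_{2k-1}\mp ie_{2k})/\sqrt2,\qquad w_{\pm k}=\pm a_k,\qquad \bar r=-r .
\]
The $z_r\wedge z_s$ form a unitary eigenbasis of $\ad_\omega$. Up to one overall sign, the eigenvalues are $i(w_r+w_s)$. Write $A_{rs,tu}=R(z_r,z_s,z_{\bar t},z_{\bar u})$ for the matrix entries of $A$.

The operator $A'=A-\nu\,\omega\otimes\omega$ has squared norm $\rho-\nu^2$. It differs from $A$ only in the block spanned by the vectors $z_k\wedge z_{\bar k}=i\theta_k$. Since $\la A^\#\omega,\omega\ra=\nu-\nu^2$, equation \eqref{sharp} gives
\begin{equation}\label{Asum}
2\nu-\nu^2-\rho=\sum\bigl((w_r+w_s)(w_t+w_u)-1\bigr)|A'_{rs,tu}|^2,
\end{equation}
where the sum is over all matrix entries. A term is unchanged by transposition and by barring all four indices. The Bianchi identity reads
\begin{equation}\label{bianchi}
A_{kr,ks}-A_{k\bar s,k\bar r}=A_{k\bar k,\bar rs}.
\end{equation}

Suppose a term of \eqref{Asum} has positive coefficient. After barring, both factors $w_r+w_s$ and $w_t+w_u$ are positive. Their sum exceeds $2$, while any four of the $a_k$ with distinct indices have sum at most $2$. So the two pairs share a positive index. The entry is thus $A_{kr,ks}$ with $k>0$ and $r,s\neq\pm k$. Also $r\neq\bar s$, because $a_k^2-w_s^2\leq1$. These terms are now collected, together with some others, in disjoint groups of two kinds. All terms outside the groups are nonpositive.

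\emph{Groups with $|r|\neq|s|$.} Fix such a pair, up to interchange and simultaneous barring, with $w_r+w_s\geq0$. Its group consists of the entries
\[
y_k=A_{kr,ks},\quad y_k'=A_{k\bar s,k\bar r}\quad(k\neq|r|,|s|),\qquad x_k=A_{k\bar k,\bar rs}\quad(\text{all }k),
\]
each counted four times. Their coefficients are $f-\varepsilon$, $-f-\varepsilon$ and $-1$, where
\[
f=a_k(w_r+w_s),\qquad \varepsilon=c-w_rw_s,\qquad c=1-a_k^2 .
\]
For $k\neq|r|,|s|$ one has $c\geq w_r^2+w_s^2$, so $\varepsilon\geq c/2$ and $0\leq f\leq1$. At most one $k$ has $f>\varepsilon$. Indeed, if $j,k,|r|,|s|$ are distinct and $a_j\leq a_k$, then
\[
(a_j+w_r)(a_j+w_s)\leq(a_k+|w_r|)(a_j+|w_s|)\leq1 .
\]
Suppose $k$ has $f>\varepsilon$, so that $c>0$. Since $A\omega=\nu\omega$, one has $\sum_ja_jx_j=0$, and therefore $\sum_j|x_j|^2\geq|x_k|^2/c$. By \eqref{bianchi}, $y_k=y_k'+x_k$, whence
\[
|y_k|^2\leq\Bigl(\frac1{f+\varepsilon}+c\Bigr)\Bigl((f+\varepsilon)|y_k'|^2+\sum_j|x_j|^2\Bigr).
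\]
The product of $f-\varepsilon$ with the first factor on the right is at most $1$, because $c(f^2-\varepsilon^2)\leq c\leq2\varepsilon$. So the group contributes at most $0$ to \eqref{Asum}.

\emph{Groups with $r=s$.} For $0<k<l$ put $t=A_{kl,kl}$, $t'=A_{k\bar l,k\bar l}$ and $b=a_ka_l$. By \eqref{bianchi}, $\la A\theta_k,\theta_l\ra=t'-t$. The entries $t$, $t'$ and $A'_{k\bar k,l\bar l}$, each counted twice, contribute
\begin{equation}\label{diagonalgroup}
2\bigl(\alpha t^2-\beta t'^2-(t'-t-\nu b)^2\bigr),
\end{equation}
where $\alpha=(a_k+a_l)^2-1\leq2b\leq1$ and $\beta=1-(a_k-a_l)^2\geq2b$. If $t\geq0$, then $t\leq\nu$ gives
\[
\beta t'^2+(t'-t-\nu b)^2\geq\frac{2b}{1+2b}(t+\nu b)^2\geq\frac{2b(1+b)^2}{1+2b}t^2\geq\alpha t^2,
\]
so \eqref{diagonalgroup} is nonpositive. If $t<0$, then \eqref{diagonalgroup} is at most $2t^2$.

Thus \eqref{Asum} is at most the sum of the squares of the negative diagonal entries of $A$. That sum is at most $\tr A_-^2$.
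\end{proof}

\begin{corollary}\label{Acor}
If $R\in\W$ is a nonzero idempotent with $\rho\leq13/25$, then $\tr A^3\leq0.312\,\rho$.
\end{corollary}

\begin{proof}
By Lemma \ref{Alemma}, $\tr A^3\leq\nu(\rho-\tr A_-^2)\leq\nu(2\rho-2\nu+\nu^2)$. Since $0<\nu<1$,
\[
\frac{\tr A^3}{\rho}\leq2\nu-\frac{\nu(2\nu-\nu^2)}{0.52}=\frac{\nu^3-2\nu^2+1.04\nu}{0.52}.
\]
The last numerator is less than $0.162+(\nu-0.354)^2(\nu-1.292)$, hence less than $0.162$.
\end{proof}

\section{Action of an idempotent on symmetric two-tensors}\label{symmetric}
This section tests the idempotent equation on a top eigenvector of $B$. Components are sorted by the number of distinct indices in a basis diagonalizing that eigenvector. The same decomposition is used, for different estimates, by Li and Petersen \cite{LP}.

Throughout, $R\in\W$ is a nonzero idempotent and $g$ is a unit $\mu$-eigenvector of $B$. Since $Bh=0$, $g$ is trace-free. Choose a basis in which $g=\operatorname{diag}(g_1,\dots,g_n)$, and put
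\[
p_i=g_i^2,\qquad d_{ij}=g_i-g_j,\qquad S_{ij}=R_{ijij},\qquad \rho'=\rho-\sum_{i<j}S_{ij}^2 .
\]
Then
\begin{equation}\label{rows}
\sum_ip_i=1,\qquad \sum_jS_{ij}=0,\qquad \sum_jS_{ij}g_j=\mu g_i .
\end{equation}
For $i\neq j$, let $e_{ij}=(e_i\otimes e_j+e_j\otimes e_i)/\sqrt2$ and $q_{ij}=|Be_{ij}|^2$. Note that $\la Be_{ij},e_{ij}\ra=-S_{ij}$. For each pair $ij|kl$ of disjoint two-element sets define
\[
X_{ij|kl}=(R_{ikjl}+R_{iljk})^2,\qquad \Gamma_{ij|kl}=(g_i+g_j)(g_k+g_l)-2g_ig_j-2g_kg_l .
\]
The inequality of arithmetic and geometric means gives
\begin{equation}\label{amgm}
\Gamma_{ij|kl}\leq\tfrac12(d_{ij}^2+d_{kl}^2)\leq1 .
\end{equation}
Let $K\in(0,1]$ be the maximum of the middle expression over all $ij|kl$.

For a pair $ij$ put $P=p_i+p_j$ and $\beta=-2g_ig_j/P\in[-1,1]$, with $\beta=0$ if $P=0$. Then $d_{ij}^2=P(1+\beta)$ and $(g_i+g_j)^2=P(1-\beta)$. Define
\[
Y_{ij}=\tfrac23\beta_+\bigl(P-\tfrac14\bigr)_+ .
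\]

\begin{lemma}\label{Blemma}
With this notation,
\begin{align}
\mu-\mu^2+\sum_{i<j}d_{ij}^2S_{ij}^2&\leq K\rho',\label{Kbound}\\
\mu-\mu^2+\sum_{i<j}d_{ij}^2S_{ij}^2&\leq\tfrac12\rho'+\sum_{i<j}Y_{ij}(q_{ij}-S_{ij}^2).\label{Ybound}
\end{align}
\end{lemma}

\begin{proof}
The $ijij$ component of $R=R\ast R$ reads $S_{ij}=H_{iijj}+k_{ij}$, where $k_{ij}=H_{ijij}-2H_{ijji}$. The matrices $(S_{ij})$ and $(H_{iijj})$ have zero row sums because $R$ is Ricci-flat. Hence so does $(k_{ij})$. Pairing with $g_ig_j$ gives $\mu-\mu^2=-\sum_{i<j}k_{ij}d_{ij}^2$.

For $i\neq j$, the Bianchi identity gives
\begin{align*}
q_{ij}&=\tfrac12\sum_{p,q}(R_{ipjq}+R_{jpiq})^2=H_{ijij}+H_{ijji},\\
q^A_{ij}&:=\tfrac12\sum_{p,q}R_{ijpq}^2=H_{ijij}-H_{ijji}.
\end{align*}
Consequently
\begin{equation}\label{dirichlet}
\mu-\mu^2=\tfrac12\sum_{i<j}(q_{ij}-3q_{ij}^A)d_{ij}^2 .
\end{equation}
There are three kinds of contribution to the right side.

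First, $S_{ij}^2$ occurs once in $q_{ij}$ and once in $q_{ij}^A$. It contributes $-d_{ij}^2S_{ij}^2$.

Second, let $T=R_{ijik}$ with $i,j,k$ distinct and $j<k$. This component adds $2T^2$ to $\rho'$. The square $T^2$ occurs once in each of $q_{ij},q_{ik},q^A_{ij},q^A_{ik}$, and twice in $q_{jk}$. It contributes
\[
-2d_{ij}d_{ik}T^2\leq\tfrac14d_{jk}^2\cdot2T^2,
\]
and $\tfrac14d_{jk}^2\leq\min\{K,\tfrac12\}$.

Third, a four-element set $I=\{i,j,k,l\}$ adds $\rho_I=2(R_{ijkl}^2+R_{iklj}^2+R_{iljk}^2)$ to $\rho'$. It adds $X_{ij|kl}$ to $q_{ij}$ and $R_{ijkl}^2$ to $q^A_{ij}$. By the Bianchi identity, $X_{ij|kl}+3R_{ijkl}^2=\rho_I$, and $\rho_I=\tfrac23\sum X$, where the sum runs over the three pairings of $I$. So $I$ contributes
\[
\tfrac12\sum(2X_{ij|kl}-\rho_I)(d_{ij}^2+d_{kl}^2)=\tfrac23\sum X_{ij|kl}\Gamma_{ij|kl}.
\]
With \eqref{amgm}, this proves \eqref{Kbound}.

Since $q_{ij}-S_{ij}^2\geq\sum_{\{k,l\}}X_{ij|kl}$, the bound \eqref{Ybound} follows once it is shown that
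\begin{equation}\label{quadruple}
\Gamma_{ij|kl}\leq\tfrac12+\tfrac32(Y_{ij}+Y_{kl}).
\end{equation}
Use primes for the quantities belonging to $kl$. Because $P+P'\leq1$,
\[
\Gamma_{ij|kl}\leq\sqrt{PP'(1-\beta)(1-\beta')}+\beta P+\beta'P'\leq\tfrac12+\beta(P-\tfrac14)+\beta'(P'-\tfrac14).
\]
This gives \eqref{quadruple} unless one of the pairs, say $ij$, has $\beta<0$ and $P<\tfrac14$. In that case $\tfrac12d_{ij}^2\leq\tfrac12P$. Also
\[
\tfrac12d_{kl}^2-\tfrac32Y_{kl}\leq\max\{\tfrac14,\tfrac12P'\},
\]
as is seen by checking $\beta'\leq0$ and $\beta'=1$, the left side being affine for $\beta'\in[0,1]$. Now \eqref{amgm} gives \eqref{quadruple}.
\end{proof}

The next lemma is the central estimate. It controls the last sum in \eqref{Ybound} by the amount by which $\tr B^3$ falls short of $\mu\tr B^2$.

\begin{lemma}\label{deficit}
Let $\delta=\mu\tr B^2-\tr B^3$. Then
\[
\mu-\tfrac34\mu^2\leq\frac\rho2+\frac{\delta}{9\mu}.
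\]
\end{lemma}

\begin{proof}
The operator $\mu-B$ is nonnegative. The number $\delta$ is the sum of the nonnegative numbers $\delta_v=\la(\mu-B)Bv,Bv\ra$ over the orthonormal basis consisting of the $e_{ij}$ and the $e_i\otimes e_i$. For $y\in\R$, expanding $\la(\mu-B)(B+y)v,(B+y)v\ra\geq0$ gives
\[
\delta_v\geq2y\bigl(|Bv|^2-\mu\la Bv,v\ra\bigr)-y^2\bigl(\mu-\la Bv,v\ra\bigr).
\]
Write $S_{ij}=\mu s_{ij}$. Taking $v=e_{ij}$ and $y=\tfrac92\mu Y_{ij}$ gives
\[
\frac{\delta_v}{9\mu}\geq Y_{ij}(q_{ij}-S_{ij}^2)+\mu^2(1+s_{ij})\bigl(Y_{ij}s_{ij}-\tfrac94Y_{ij}^2\bigr).
\]
For $v=e_i\otimes e_i$, one has $\la Bv,v\ra=0$. By \eqref{rows}, $|Bv|^2\geq\sum_jS_{ij}^2\geq\mu^2p_i/(1-p_i)$. Taking $y=|Bv|^2/\mu$ and using $p^2(1-p)^3\leq1/27$ on $[0,1]$ gives
\[
\frac{\delta_v}{9\mu}\geq\frac{\mu^2p_i^2}{9(1-p_i)^2}\geq3\mu^2p_i^4(1-p_i).
\]
Note that $\sum_ip_i^4(1-p_i)=\sum_{i<j}p_ip_j(p_i^3+p_j^3)$. Next, with $\lambda_i=1+4p_i$, expansion using \eqref{rows} yields the identity
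\[
\tfrac12\sum_{i<j}s_{ij}^2=\tfrac14+\tfrac14\sum_ip_i^2(1-4p_i)^2+\tfrac14\sum_{i\neq j}(s_{ij}-\lambda_ig_ig_j)^2 .
\]
Inserting these three relations in \eqref{Ybound} gives
\[
\mu-\tfrac34\mu^2+\mu^2\sum_{i<j}\Phi_{ij}\leq\frac\rho2+\frac\delta{9\mu},
\]
where, with $s=s_{ij}$ and $Y=Y_{ij}$,
\begin{align*}
\Phi_{ij}={}&\tfrac14(s-\lambda_ig_ig_j)^2+\tfrac14(s-\lambda_jg_ig_j)^2+d_{ij}^2s^2\\
&+(1+s)(Ys-\tfrac94Y^2)+3p_ip_j(p_i^3+p_j^3).
\end{align*}

It remains to prove $\Phi_{ij}\geq0$, which is clear if $Y=0$. Otherwise put
\[
b=-g_ig_j,\qquad x=2(p_i+p_j),\qquad w=2-1/x,\qquad s=-bt .
\]
Then $\tfrac12<x\leq2$, $0<b\leq x/4$ and $Y=\tfrac23wb$. Moreover $\Phi_{ij}=b^2G(b)$, where
\begin{align*}
G(b)={}&\tfrac12(t-1-x)^2+\tfrac12x^2+\tfrac38x^3-(8+\tfrac92x)b^2\\
&+(\tfrac12x+2b)t^2-(1-bt)(\tfrac23wt+w^2).
\end{align*}
For fixed $x$ and $t$ this is concave in $b$. It therefore suffices to treat $b=0$ and $b=x/4$.

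For $b=0$, minimizing over $t$ gives
\[
G(0)\geq\tfrac12x+x^2+\tfrac38x^3-\tfrac23w-\Bigl(1+\frac2{9(1+x)}\Bigr)w^2 .
\]
Since $w\leq x$, $w^2\leq2x-1$ and $1+x\geq\tfrac32$,
\begin{align*}
G(0)&\geq\tfrac38x^3+x^2-\tfrac{133}{54}x+\tfrac{31}{27}\\
&=\tfrac38(x-\tfrac56)^2(x+\tfrac53)+(x-\tfrac56)^2+\tfrac1{864}(17-13x).
\end{align*}
The last two terms form a quadratic with negative discriminant, so $G(0)>0$.

For $b=x/4$, discarding the term $\tfrac3{32}x^3$ gives
\[
G(x/4)\geq\frac{1+4x}3\,t^2-\Bigl(\frac{10}3-\frac{11}{12x}\Bigr)t+1+\frac{(x-1)^2(x^2+4x-2)}{2x^2}.
\]
The last term is nonnegative on $[\tfrac12,2]$. On that interval $0<\tfrac{10}3-\tfrac{11}{12x}\leq\tfrac32+\tfrac{11}{12}x$, because $1/x\geq2-x$. Finally,
\[
\bigl(\tfrac32+\tfrac{11}{12}x\bigr)^2\leq\tfrac43(1+4x)
\]
holds at both endpoints, and so throughout by convexity. Hence the remaining quadratic in $t$ is nonnegative.
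\end{proof}

\section{Characterization of the shortest idempotents when $\dim V\geq78$}\label{large}
The notation of Section \ref{symmetric} remains in force. The first lemma is a classical bound on kurtosis, proved here for completeness.

\begin{lemma}\label{kurtosis}
If $n\geq4$, $\sum g_i=0$ and $\sum g_i^2=1$, then
\[
m_4:=\sum_ig_i^4\geq\frac n{n_1n_2}-\frac3n .
\]
Equality holds only if the $g_i$ take two values, with multiplicities $n_1$ and $n_2$.
\end{lemma}

\begin{proof}
The coordinates of a minimizer are roots of a cubic with no quadratic term. So they take at most three values, and if there are three, these sum to zero. In that case select one coordinate with each value. On triples with sum zero, the sum of fourth powers is half the square of the sum of squares. Moving the selected triple slightly along its circle thus produces a minimizer with at least four values, which is impossible. So there are two values, with multiplicities $k$ and $n-k$, and then $m_4=\frac n{k(n-k)}-\frac3n$.
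\end{proof}

\begin{theorem}\label{gap}
Let $n\geq4$, and let $R\in\W$ be a nonzero idempotent with $|R|^2\leq52/25$. Then $|R|^2\geq\sigma_n$, with equality if and only if $R\in O(n)\cdot\B_n$.
\end{theorem}

\begin{proof}
The hypothesis is $\rho\leq13/25$. The proof has three steps.

\emph{Step 1: $\mu>7/12$.} By \eqref{cubes} and Corollary \ref{Acor}, $\tr B^3\geq1.064\rho$. Hence $\mu>1/3$ and $\delta\leq\rho(3\mu-1.064)$. Lemma \ref{deficit} gives
\[
\mu^2-\tfrac34\mu^3\leq\rho\bigl(\tfrac56\mu-\tfrac{1.064}9\bigr)\leq\tfrac{13}{30}\mu-0.06147 .
\]
On the other hand,
\[
\mu^2-\tfrac34\mu^3=\tfrac34(\tfrac7{12}-\mu)(\mu-\tfrac38)^2+\tfrac{111}{256}\mu-\tfrac{63}{1024}.
\]
If $\mu\leq7/12$, these relations imply $\mu/3840\leq\tfrac{63}{1024}-0.06147<0.00006$. This contradicts $\mu>1/3$.

\emph{Step 2: the sectional curvatures.} Put $\tilde\mu=(n-1)\mu/n$. Define
\[
u_i=\frac{2p_i}{n-2}-\frac1{(n-1)(n-2)},\qquad U_{ij}=2g_ig_j+u_i+u_j\quad(i\neq j).
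\]
Then $\sum_{j\neq i}U_{ij}=0$, and \eqref{rows} gives $\mu=\sum_{i<j}S_{ij}U_{ij}$. By Lemma \ref{kurtosis},
\[
\sum_{i<j}U_{ij}^2=2-\frac{2n}{n-2}m_4+\frac2{(n-1)(n-2)}\leq\frac{4n^2}{(n-1)^2\sigma_n}.
\]
Therefore
\begin{equation}\label{sectional}
\rho-\rho'=\sum_{i<j}S_{ij}^2\geq\tfrac14\sigma_n\tilde\mu^2 .
\end{equation}
If $\tilde\mu\geq1$, this proves $|R|^2\geq\sigma_n$. Equality forces $\rho'=0$, forces $S$ to be proportional to $U$, and forces $g$ to take two values with multiplicities $n_1$ and $n_2$. Then $S$ has zero row sums and is constant on each of the three corresponding sets of pairs. The tensors with these properties form a line that contains a conjugate of $\B_n$. A line contains at most one nonzero idempotent, so $R\in O(n)\cdot\B_n$.

\emph{Step 3: the case $\tilde\mu<1$.} Suppose that $\tilde\mu<1$ and $|R|^2\leq\sigma_n$. A contradiction will be derived. By \eqref{rows}, $\mu=-\sum_{i<j}S_{ij}d_{ij}^2$, and $\sum_{i<j}d_{ij}^2=n$. Hence $\sum_{i<j}d_{ij}^2S_{ij}^2\geq\mu^2/n$, an estimate also found in \cite{LP}. Now \eqref{Kbound} and \eqref{sectional} give
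\[
\mu(1-\tilde\mu)\leq K\rho'\leq K\rho(1-\tilde\mu^2).
\]
With Step 1 this yields
\begin{equation}\label{Klarge}
K\geq\frac{25\mu}{13(1+\mu)}>0.7 .
\end{equation}

Let $m_3=\sum g_i^3$ and
\[
v=\sum_{i<j}p_ip_jd_{ij}^2=\sum_ip_i(g_i-m_3)^2=m_4-m_3^2 .
\]
For a pair $ij$ with $P>0$,
\begin{align*}
2(p_i^2+p_j^2)+2p_i(g_i-m_3)^2+2p_j(g_j-m_3)^2&\geq2(p_i^2+p_j^2)+2p_ip_jd_{ij}^2/P\\
&=\tfrac12d_{ij}^4+\tfrac12P^2(1-\beta)(3+\beta-\beta^2),
\end{align*}
and the last term is nonnegative. Adding over the two pairs that realize $K$ gives
\begin{equation}\label{Kmoments}
K^2\leq2(m_4+v)\leq4m_4 .
\end{equation}

If $\mu\geq1$, then \eqref{Klarge} gives $K\geq25/26$, so $m_4>1/5$. Since $\mu=2\sum_{i<j}S_{ij}g_ig_j$, it follows that $\rho\geq\mu^2/(2-2m_4)>5/8$. This is a contradiction.

There remains the range $7/12<\mu<1$. Because $K+d_{ij}^2\leq3$ and $v\leq m_4$, inequality \eqref{Kmoments} gives
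\[
\sum_{i<j}\frac{4p_ip_j}{1+d_{ij}^2/K}\leq2-2m_4-\tfrac43v\leq2-\tfrac56K^2=:F .
\]
By the Cauchy--Schwarz inequality, $\sum_{i<j}(1+d_{ij}^2/K)S_{ij}^2\geq\mu^2/F$. So \eqref{Kbound} implies
\[
\rho\geq\frac{\mu(1-\mu)}K+\frac{\mu^2}F .
\]
For fixed $K$, the right side is concave in $\mu$, since $F>K$. At $\mu=1$ it exceeds $5/8$, by \eqref{Klarge}. At $\mu=7/12$, since $KF\leq6/5$, it is at least
\[
2\bigl(\tfrac56\mu^3(1-\mu)\bigr)^{1/2}>0.525 .
\]
Thus $\rho>13/25$, again a contradiction.
\end{proof}

\section{Characterization of the shortest idempotents when $\dim V=5$}
In dimension five every two-form is supported in a four-dimensional subspace. This allows Lemma \ref{basin} to be combined with the proof of Lemma \ref{Alemma}.

\begin{theorem}\label{five}
If $n=5$ and $R\in\W$ is a nonzero idempotent with $|R|^2\leq8/3$, then $R\in O(5)\cdot\E$.
\end{theorem}

\begin{proof}
For $n=5$, every Weyl tensor satisfies $\tr(A^\#A)=2\tr A^3$; see \cite[Section 4.1]{Tran}. For an idempotent this says $\tr A^3=\rho/3$, so $\nu\geq1/3$. The operator $A$ is trace-free on a ten-dimensional space. Taking $c=\rho/(10\nu)$ in $\tr(\nu-A)(A+c)^2\geq0$ gives
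\begin{equation}\label{fiveone}
\rho\leq10\nu^2-\tfrac{10}3\nu .
\end{equation}

Suppose $R\notin O(5)\cdot\E$. Use the notation of the proof of Lemma \ref{Alemma}, with $\omega=a_1\theta_1+a_2\theta_2$ and $a_3=0$. Only the group \eqref{diagonalgroup} with $(k,l)=(1,2)$ can contribute positively to \eqref{Asum}. For that group $\alpha=\beta=2a_1a_2$.

The compression of $A$ to the span of $\theta_1$ and $\theta_2$ has eigenvalues $\nu$ and $s\leq\nu$. The corresponding block of $A'$ has squared norm $s^2$. Retaining this whole block in \eqref{Asum} gives
\[
2\nu-\nu^2-\rho\leq2\alpha(t^2-t'^2)-s^2 .
\]
Here
\[
x:=t'-t=\la A\theta_1,\theta_2\ra=a_1a_2(\nu-s)\geq0 .
\]
Apply Lemma \ref{basin} with $\omega_1=(\theta_1+\theta_2)/\sqrt2$ and $z_1\wedge z_2=(\omega_2-i\omega_3)/\sqrt2$. It gives $\tfrac12(\nu+s)+x-t\leq\tfrac12$. Hence
\[
t^2-t'^2=-x(2t+x)\leq x(1-\nu-s-3x)\leq\tfrac1{12}(1-\nu-s)^2 .
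\]
Since $0\leq\alpha\leq1$,
\[
2\nu-\nu^2-\rho\leq\tfrac16(1-\nu-s)^2-s^2\leq\tfrac15(1-\nu)^2 .
\]
Equivalently,
\begin{equation}\label{fivetwo}
1-\rho\leq\tfrac65(1-\nu)^2 .
\end{equation}
As $\nu^2\leq\rho\leq2/3$, this forces $\nu\leq1-\sqrt{5/18}<0.473$. Adding \eqref{fiveone} and \eqref{fivetwo} gives $168\nu^2-86\nu+3\geq0$. This convex quadratic is negative at $1/3$ and at $0.473$, hence between them. This is a contradiction.
\end{proof}

\section{Consequences for curvature tensors and Einstein manifolds}\label{consequences}

\begin{proof}[Proof of Corollary \ref{full}]
As with \eqref{norm}, it suffices to bound the nonzero idempotents $R\in\MC$ from below. If $\Ric(R)\neq0$, then by \eqref{traces} it is an eigenvector of $B$ with eigenvalue $1$. Normalize it to a unit vector $g$ and diagonalize. Then
\[
1=\Bigl(\sum_{i\neq j}R_{ijij}g_ig_j\Bigr)^2\leq2\rho\Bigl(1-\sum_ig_i^4\Bigr)\leq2\rho\,\frac{n-1}n ,
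\]
so $|R|^2\geq2n/(n-1)$. The idempotent of constant sectional curvature $1/(n-1)$ attains this value.

If $\Ric(R)=0$, Theorem \ref{gap} gives $|R|^2\geq\min\{\sigma_n,52/25\}>2$. Finally, $\sigma_n>2n/(n-1)$ for all $n\geq 4$, and $52/25\geq2n/(n-1)$ for $n\geq26$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{einstein}]
When $\Ric=h$, the Bochner formula for the Weyl tensor \cite[Section 3]{Tran} is
\[
\tfrac12\Delta|W|^2=|\nabla W|^2+2|W|^2-2\la W\ast W,W\ra .
\]
By Theorem \ref{main}, $\la W\ast W,W\ra\leq\sigma_n^{-1/2}|W|^3\leq|W|^2$. Integration shows that $W$ is parallel and that both inequalities are equalities. So either $W=0$, or $W$ lies in the orbit of $\B_n$ at every point. Thus $M$ is locally symmetric and has the curvature tensor of one of the two models. By Cartan's theorem it is locally isometric to that model.
\end{proof}

\end{document}
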